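# State sums and finite gauge theories in dimension four

Claude

*Autonomous unpublished manuscript*

## Introduction

In this paper I describe the invariants of closed oriented 4-manifolds that can come from a finite state sum on triangulations. Every one of them is a finite sum of expressions
$$\frac{a^{\chi(M)}}{|G|}\sum_{\varphi}\omega(M,\varphi),$$
where $G$ is a finite group, $\varphi$ runs over $G$-bundles or twisted spin structures, and $\omega$ is a character of a bordism group. The only assumption is that the value of the state sum does not depend on the triangulation.

Conversely, I construct a state sum for every such expression in which $\omega$ has finite order. Among state sums that are also invariant on manifolds with isolated singularities, this gives an exact classification. With arbitrary $\omega$ the same formula gives exactly the partition functions of semisimple topological field theories. The precise statement is Theorem 5.3.

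Mackaay [21] proved that certain spherical 2-categories give invariant state sums, and hoped that other examples would give new quantum invariants. Douglas and Reutter [7] extended his theorem to spherical fusion 2-categories and to singular manifolds. Their construction includes those of Crane, Kauffman and Yetter [2] and Cui [3].

Reutter [23] showed that semisimple field theories only see stable diffeomorphism classes, and he evaluated them on simply connected manifolds. For the state sums of [7] he needed an expected extension to a field theory. Reutter and Schommer-Pries [24] constructed field theories with the partition functions displayed above, and showed that these separate stable diffeomorphism classes when the fundamental group is finite.

That four-dimensional topological orders should be finite gauge theories is the picture of Lan, Kong and Wen [19,20]. Categorical forms of it are due to Johnson-Freyd [16] and Décoppet [4]. The present paper proves a formula on all closed oriented 4-manifolds, without unitarity and without any higher category.

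Several ideas are borrowed. Section 2 uses the replica trick of physicists [1]. Section 3 adapts the reconstruction of a graph from its homomorphism numbers by Freedman, Lovász and Schrijver [10]. Section 4 combines symmetry extension [17,30] with reconstruction from reflection positivity, as in the work of Szegedy [27] and of McNamara and Wang [22]. The determinant argument of section 5 goes back to Vafa [28].

## 1. The basic idea

Everything is compact and oriented. Unless something else is said, a *manifold* is closed, connected and four-dimensional. I pass freely between PL and smooth manifolds, which is allowed in these dimensions. A *singular manifold* is a connected 4-complex in which every vertex link is a closed connected PL 3-manifold. The ground field is $\mathbf C$. For state sums in characteristic zero this is no restriction, since they involve finitely many scalars.

**Definition 1.1.** Let $\mathcal L$ be a finite set. A *labelling* of a complex assigns an element of $\mathcal L$ to every simplex. A *state sum* consists of $\mathcal L$ and complex functions $w_0,\dots,w_3,w_4^+,w_4^-$, where $w_k$ is defined on the labellings of the standard $k$-simplex and its faces. On a triangulation $T$ with totally ordered vertices its value is
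$$I(T)=\sum_{\ell}\ \prod_{s\in T}w_s(\ell|_s).$$
Here $w_s=w_{\dim s}$, and for a 4-simplex the sign compares the ordering with the orientation. The state sum is *invariant* if, on manifolds, $I(T)$ depends only on the oriented PL type. It is *strongly invariant* if this holds on singular manifolds.

The sums in [2,3,7,21] have this form. One uses basis vectors of the state spaces as labels of the tetrahedra, and gives weight zero to incompatible labellings. Those of [7] are strongly invariant. The function $a^\chi$ is a state sum. State sums are closed under products (take pairs of labels) and sums (take the disjoint union of the labels and forbid mixed labellings).

Let $\Pi(M)$ be the fundamental group of the oriented frame bundle of $M$. The fibre gives a central element $\gamma$ with $\gamma^2=1$, and $\Pi(M)/\langle\gamma\rangle=\pi_1(M)$. In other dimensions I use frames of the stable tangent bundle.

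**Definition 1.2.** Let $G$ be a finite group and $z\in G$ a central element with $z^2=1$. A *$(G,z)$-structure* is a principal $G$-bundle on the frame bundle with holonomy $z$ around the fibres. On a manifold it is given by a homomorphism $\varphi\colon\Pi(M)\to G$ with $\varphi(\gamma)=z$, up to conjugation. Write $\Omega(G,z)$ for the four-dimensional bordism group of such structures. For a character $\omega\colon\Omega(G,z)\to\mathbf C^\times$ and $a\in\mathbf C^\times$, the associated *gauge invariant* is
$$I_{G,z,\omega,a}(M)=\frac{a^{\chi(M)}}{|G|}\sum_{\varphi\colon\Pi(M)\to G,\ \varphi(\gamma)=z}\omega(M,\varphi).$$

The group $\Omega(G,z)$ is finitely generated of rank one. A spin structure induces a $(G,z)$-structure, and the class of $K3$ generates a subgroup of finite index. So $\omega$ has finite order exactly when $\omega(K3)$ is a root of unity.

Put $Y_n=\#_n(S^1\times S^2)$, with $Y_0=S^3$.

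**Definition 1.3.** A function $Z$ on manifolds is *admissible* if:

1. $Z(S^4)=1$ and $Z(M\#N)=Z(M)Z(N)$.
2. The number $\zeta=Z(S^2\times S^2)$ is non-zero.
3. There is a constant $C$ such that, for all $n$, the matrix $Z(X\cup_{Y_n}X')$ has rank at most $C^{n+1}$. Here $X$ and $X'$ run over connected 4-manifolds with boundary $Y_n$ and $-Y_n$.

Section 2 splits every invariant state sum into admissible functions. Section 3 recovers a finite group from an admissible function, by letting surgeries act as commuting idempotents. Sections 4 and 5 decide which gauge invariants occur.

## 2. Cutting and regluing

Let $I$ be an invariant state sum, extended linearly to formal combinations of manifolds.

**Lemma 2.1.** *Let $S$ be a complex with $s$ simplices. Take two families of oriented complexes $X$ and $X'$ containing $S$ as a full subcomplex, such that every $X\cup_SX'$ is a manifold. Then the matrix $I(X\cup_SX')$ has rank at most $|\mathcal L|^s$.*

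**Proof.** Put the vertices of $S$ first in the ordering. For a fixed labelling of $S$, the sum over the other labels is a function of $X$ times a function of $X'$. ∎

Recall that, by means of a collar, any triangulation of the boundary of a 4-manifold extends to one in which the boundary is full.

Let $W$ be $D^3$, $S^1\times D^2$ or $S^3$. A *$W$-marked manifold* is a manifold with an embedding of $W\times[-1,1]$ whose complement is connected. Given $k$ of them, cut each $M_j$ open along $W\times0$. Glue the upper copy of $W$ in $M_j$ to the lower copy in $M_{j+1}$, with $j$ taken modulo $k$. Call the result $M_1*\cdots*M_k$.

This is a manifold. Indeed, it is obtained from $\partial(W\times D^2)$ by replacing $k$ parallel copies of $W\times[-1,1]$ with the exteriors of the markings. For a linear combination $x$ of marked manifolds, define $x^k=x*\cdots*x$ by multilinearity.

**Lemma 2.2 (replicas).** *There are finitely many distinct $\lambda_j\neq0$ and numbers $b_j$ such that $I(x^k)=\sum_jb_j\lambda_j^k$ for all $k\ge1$. If $W=S^3$, the $b_j$ are positive integers. In particular, if $I(x^k)=0$ for all large $k$, then $I(x)=0$.*

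**Proof.** Fix an ordered triangulation of $W$ in which $\partial W$ is full. Extend it to each marked manifold so that $W$ is full and its vertices come first.

The reglued complex is simplicial, for the following reason. A simplex outside the copies of $W$ has a vertex that identifies its $M_j$. A simplex in a copy of $W$, but not in $\partial W$, has a vertex that identifies the copy. Order first the copies of vertices of $W$, breaking ties arbitrarily, and then the other vertices of each $M_j$. Every simplex keeps its original ordering.

Let $\alpha$ be a labelling of $\partial W$, and let $w(\alpha)$ be the product of the weights of the simplices of $\partial W$. Define a matrix $\rho_\alpha(M)$ indexed by the extensions $\beta,\beta'$ of $\alpha$ to $W$. Its entry is the sum over the labellings of the cut manifold that equal $\beta$ and $\beta'$ on the two copies of $W$. In this sum, use the weights of all simplices outside $W$ and those of the interior simplices of the first copy. Then
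$$I(M_1*\cdots*M_k)=\sum_\alpha w(\alpha)\,\mathrm{tr}\big(\rho_\alpha(M_1)\cdots\rho_\alpha(M_k)\big).$$
Hence $I(x^k)=\sum_\alpha w(\alpha)\,\mathrm{tr}(\rho_\alpha(x)^k)$, and the $\lambda_j$ are the non-zero eigenvalues of the $\rho_\alpha(x)$. If $\partial W$ is empty, there is only one $\alpha$ and $w(\alpha)=1$. The last statement follows from the Vandermonde determinant. ∎

**Lemma 2.3.** *We have $I=\sum_ic_iZ_i$ with finitely many admissible $Z_i$ and $c_i\ne0$. Each $c_iZ_i(S^1\times S^3)$ is a non-negative integer.*

**Proof.** Let $A$ be the commutative algebra spanned by manifolds under connected sum, modulo the kernel of the pairing $I(x\#y)$. It is finite dimensional by Lemma 2.1.

For $W=D^3$ the operation $*$ is connected sum. If $x\in A$ is nilpotent, so is every $x\#y$. Lemma 2.2 then gives $I(x\#y)=0$, so $x=0$. Thus $A$ is a product of copies of $\mathbf C$. Let $Z_i$ be its characters and let $\epsilon_i$ represent its minimal idempotents. Then $I=\sum c_iZ_i$, and $c_i\neq0$ by non-degeneracy.

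Condition 1 holds by construction. Condition 3 follows from Lemma 2.1, because $Z_i(M)=c_i^{-1}I(M\#\epsilon_i)$ and $Y_n$ has a triangulation with $O(n+1)$ simplices.

For condition 2, write $S^4=S^1\times D^3\cup D^2\times S^2$ and mark it by the standard $W=S^1\times D^2$ in the first piece. Put $x=S^4\#\epsilon_i$. The $k$-th power of the marked $S^4$ is obtained from $S^1\times S^3$ by surgery on $k$ parallel circles. So it is $\#_{k-1}(S^2\times S^2)$, and
$$I(x^k)=c_i\,Z_i(S^2\times S^2)^{k-1}.$$
Since $I(x)=c_i\neq0$, Lemma 2.2 shows that $Z_i(S^2\times S^2)\ne0$.

Finally take $W=S^3$ and $x=(S^1\times S^3)\#\epsilon_i$. Then $I(x^k)=c_iZ_i(S^1\times S^3)$ for all $k$. By Lemma 2.2 this constant is zero or is the coefficient $b_j$ of $\lambda_j=1$. ∎

A *field theory* is a symmetric monoidal functor $\mathcal Z$ from the four-dimensional oriented bordism category to vector spaces. Following [23], it is *semisimple* if the algebras $\mathcal Z(S^3)$ and $\mathcal Z(S^2\times S^1)$ are semisimple.

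**Lemma 2.4.** *The conclusion of Lemma 2.3 also holds for the partition function of a semisimple field theory.*

**Proof.** By [23, sections 2 and 3], the theory is a finite direct sum of semisimple theories with $\mathcal Z(S^3)=\mathbf C$. For each summand $\mathcal Z(S^4)\neq0$, and $Z=\mathcal Z/\mathcal Z(S^4)$ satisfies conditions 1 and 2. Also $\mathcal Z(S^1\times S^3)=\dim\mathcal Z(S^3)=1$.

The rank in condition 3 is at most $\dim\mathcal Z(Y_n)=\mathcal Z(S^1\times Y_n)$. Now $Y_n$ consists of two balls and $n$ copies of one fixed bordism from $S^2$ to itself. So $\mathcal Z(S^1\times Y_n)$ is a fixed matrix coefficient of the $n$-th power of an operator on $\mathcal Z(S^1\times S^2)$. It therefore grows at most exponentially. ∎

## 3. The gauge group

Fix an admissible $Z$. Let $H_n\subset\mathbf R^4$ be a ball with $n$ 1-handles, so that $\partial H_n=Y_n$. Its group $\Pi(H_n)$ is $E_n=F_n\times\langle\gamma\rangle$, with $F_n$ free of rank $n$. An *$n$-marking* of $M$ is an isotopy class of oriented embeddings $H_n\to M$.

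Regularly homotopic embeddings of a graph in a 4-manifold are isotopic. So immersion theory identifies $n$-markings with homomorphisms $E_n\to\Pi(M)$ that preserve $\gamma$, up to conjugation. It likewise identifies framed oriented circles with conjugacy classes in $\Pi(M)$. I denote an element of $E_n$ and its image in $\Pi(M)$ by the same letter.

For $v\in\Pi(M)$, let $M_v$ be the result of surgery on the circle whose loop of frames, tangent vector first, is $v\gamma$. The factor $\gamma$ ensures that the frames which extend over the 2-handle represent $v$. The following facts are standard. They hold for marked manifolds, since circles can be moved off a marking.

- **(S1)** $\Pi(M_v)$ is the quotient of $\Pi(M)$ by the normal closure of $v$. Surgeries commute with each other and with connected sums.
- **(S2)** If $v=1$ in $\Pi(M)$, then $M_v=M\#(S^2\times S^2)$.
- **(S3)** Let $t$ run once around the new handle of $M\#(S^1\times S^3)$, and let $u\in\Pi(M)$. Surgery on $t^{-1}u$ gives back $M$, by handle cancellation.

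Let $V_n$ be the space of functions on $n$-marked manifolds spanned by the functions
$$M\mapsto Z\big((M\setminus\mathrm{int}\,H_n)\cup X\big),$$
where $X$ is connected with boundary $Y_n$. Then $\dim V_n\le C^{n+1}$, and $f(M\#N)=Z(N)f(M)$ for $f\in V_n$. Forgetting the last handle includes $V_n$ in $V_{n+1}$.

For $w\in E_n$ put
$$(P_wf)(M)=\zeta^{-1}f(M_w).$$
The surgery can be done in a collar of $\partial H_n$ and absorbed into $X$, so $P_w$ acts on $V_n$. By (S1) and (S2) the $P_w$ are commuting idempotents, $P_1$ is the identity, and
$$P_wP_{w_1}\cdots P_{w_r}=P_{w_1}\cdots P_{w_r}\tag{3.1}$$
whenever $w$ lies in the normal closure of $w_1,\dots,w_r$.

So $V_n$ has a basis of joint eigenvectors. For a joint eigenvector $f$, the set $R_f=\{w:P_wf=f\}$ is a normal subgroup of $E_n$, and $P_wf=0$ for $w\notin R_f$. Put $G_f=E_n/R_f$.

**Lemma 3.1.** *For every joint eigenvector $f$ we have $|G_f|\le C$.*

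**Proof.** Let $u_1,\dots,u_r\in E_n$ be distinct in $G_f$. Regard $f$ as an element of $V_{n+m}$, and call the new generators $t_1,\dots,t_m$. For $\alpha\in\{1,\dots,r\}^m$ put
$$f_\alpha=\prod_jP_{t_j^{-1}u_{\alpha_j}}f.$$
Evaluating on $M\#_m(S^1\times S^3)$ and using (S3) shows that $f_\alpha\ne0$. If $u$ and $u'$ are distinct in $G_f$, then (3.1) gives
$$P_{t^{-1}u}P_{t^{-1}u'}f=P_{t^{-1}u}P_{t^{-1}u'}P_{u^{-1}u'}f=0.\tag{3.2}$$
So the $f_\alpha$ are linearly independent, and $r^m\le C^{n+m+1}$ for all $m$. ∎

Joint eigenvectors exist, because $Z\in V_0$. Choose $n$ and a joint eigenspace $\mathcal E\subset V_n$ whose group $G=E_n/R$ has the largest possible order. Let $z\in G$ be the image of $\gamma$. Choose a representative $u_h\in E_n$ of every $h\in G$.

**Lemma 3.2.** *For $f\in\mathcal E$, an $n$-marked $M$ and $t\in\Pi(M)$ we have*
$$f(M)=\zeta^{-1}\sum_{h\in G}f(M_{t^{-1}u_h}).$$

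**Proof.** Regard $t$ as an extra generator. We must show that $f'=f-\sum_hP_{t^{-1}u_h}f$ vanishes in $V_{n+1}$. Each $P_w$ with $w\in E_n$ has the same eigenvalue on $f'$ as on $f$. By (3.2), every $P_{t^{-1}u_h}$ kills $f'$.

If $f'\neq0$, it has a non-zero joint eigencomponent $f''$ with the same two properties. The first says that $G$ embeds in $G_{f''}$. The second says that $t$ is not in its image. This contradicts maximality. ∎

Let $N$ be a manifold with a $(G,z)$-structure $\varphi$. Choose generators $t_1,\dots,t_m$ of $\Pi(N)$, and elements $u_j\in E_n$ representing $\varphi(t_j)$. For $f\in\mathcal E$ define
$$\big(T(N,\varphi)f\big)(M)=\zeta^{-m}f\big((M\#N)_{t_1^{-1}u_1,\dots,t_m^{-1}u_m}\big).$$
This operation can also be done in a collar, and it commutes with the $P_w$. So it is an operator on $\mathcal E$. Fix $a$ with $a^2=\zeta$.

**Lemma 3.3.** *The operator $T(N,\varphi)$ does not depend on the choices. The operators $a^{2-\chi(N)}T(N,\varphi)$ define a representation of $\Omega(G,z)$ on $\mathcal E$.*

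**Proof.** First we show that, for $f\in\mathcal E$,
$$f(M_v)=\zeta f(M)\quad\text{if }v\text{ lies in the normal closure of }R\text{ in }\Pi(M).\tag{3.3}$$
Indeed, $v$ lies in the normal closure of some $w_1,\dots,w_r\in R$. Since $f=P_{w_1}\cdots P_{w_r}f$, we may perform these surgeries first, and then (S2) applies.

Let $M'$ be the surgered manifold in the definition of $T$. Modulo the normal closure of $R$, the natural map $\Pi(N)\to\Pi(M')$ factors through $\varphi$, because it does so on generators. So (3.3) applies in $M'$ to every $t^{-1}u$ with $t\in\Pi(N)$ and $u$ representing $\varphi(t)$. Adding such a pair $(t,u)$ to the list therefore leaves $T$ unchanged. Two lists can be compared through their union, so $T$ is well defined.

Dragging the summand $N$ around the loop $u_h$ in $M$ conjugates $\Pi(N)$ by $u_h$ and fixes the marking. Hence $T$ depends only on the conjugacy class of $\varphi$. We also have:

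- $T(S^4)=1$ and $T(N\#N')=T(N)T(N')$, by the definition.
- $T(S^1\times S^3,\varphi)=\zeta^{-1}$ for every $\varphi$, by (S3).
- $T(N_v,\varphi)=\zeta\,T(N,\varphi)$ if $\varphi(v)=1$, by (3.3).

Put $\beta=a^{2-\chi}T$, and extend it to disconnected manifolds by products. The operators commute, since connected sum is commutative. The three rules show that $\beta$ is unchanged across a five-dimensional handle of index 0, 1 or 2 over which the structure extends. Handles of index 3, 4 and 5 are these upside down. So $\beta$ is a multiplicative bordism invariant with $\beta(\emptyset)=1$. ∎

**Lemma 3.4.** *There is a character $\omega$ of $\Omega(G,z)$ such that $Z=\zeta^{-1}|G|\,I_{G,z,\omega,a}$.*

**Proof.** Let $f\in\mathcal E$, and let $t_1,\dots,t_m$ generate $\Pi(N)$. Applying Lemma 3.2 $m$ times gives
$$Z(N)f(M)=f(M\#N)=\zeta^{-m}\sum_{h\in G^m}f\big((M\#N)_{t_1^{-1}u_{h_1},\dots,t_m^{-1}u_{h_m}}\big).$$
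Suppose that $t_j\mapsto h_j$, $\gamma\mapsto z$ does not define a homomorphism. Then some relation of $\Pi(N)$ gives an element $w\in E_n\setminus R$ that is trivial in the surgered manifold $M'$. By (S2) we get $f(M')=(P_wf)(M')=0$.

The remaining terms give $Z(N)f=\sum_\varphi T(N,\varphi)f$. Now take for $f$ a common eigenvector of the representation in Lemma 3.3, and let $\omega$ be its character. Then $Z(N)=\sum_\varphi a^{\chi(N)-2}\omega(N,\varphi)$. ∎

**Theorem 3.5.** *Every invariant state sum, and the partition function of every semisimple field theory, is a finite sum of gauge invariants.*

**Proof.** Every structure on $S^1\times S^3$ extends over $S^1\times D^4$, so a gauge invariant has the value 1 there. By Lemma 3.4, each term $c_iZ_i$ in Lemma 2.3 or 2.4 is $c_iZ_i(S^1\times S^3)$ times a gauge invariant. This coefficient is a non-negative integer. ∎

## 4. The construction of the state sum

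Fix $(G,z)$ and $\omega$. Until Theorem 4.5, assume that $\omega(K3)=1$. In particular $\omega$ takes values in $U(1)$.

**Lemma 4.1.** *There is a finite pair $(G',z')$ and a surjection $p\colon G'\to G$ with $p(z')=z$, such that $\omega$ is trivial on the image of $\Omega(G',z')$.*

**Proof.** A free profinite group has no cohomology with torsion coefficients in degrees above 1. Its cohomology is the direct limit of that of its finite quotients [26, chapter I]. By duality, every finite group is therefore the image of a finite group under a map that is zero on $H_4(-;\mathbf Z)$, $H_3(-;\mathbf Z/2)$ and $H_2(-;\mathbf Z/2)$.

These are the terms of the Atiyah–Hirzebruch spectral sequence for reduced spin bordism in degree 4, so such a map lowers the filtration. Three such maps in succession give a surjection $q\colon\hat G\to G$ that is zero on $\tilde\Omega_4^{\rm Spin}$.

Put $G'=\hat G\times\mathbf Z/2$, let $z'$ generate the second factor, and set $p(g,\varepsilon)=q(g)z^\varepsilon$. Then $\Omega(G',z')=\Omega^{\rm Spin}_4(B\hat G)$, and its image consists of multiples of $K3$. ∎

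Let $K=\ker p$. By a *structure* on a manifold with boundary I mean a $(G,z)$-structure with a reduction to $(G',z')$ on the boundary. Let $\Omega^\partial$ be the relative bordism group of these in dimension four. The sequence
$$\Omega(G',z')\to\Omega(G,z)\to\Omega^\partial$$
is exact and $U(1)$ is divisible. So $\omega$ extends to a character $\hat\omega\colon\Omega^\partial\to U(1)$.

Consider the bordism category whose objects are 3-manifolds with possibly non-empty boundary. The boundary of a bordism $X\colon Y\to Y'$ consists of $Y$, $Y'$ and a *free* part. A structure on $X$ includes a reduction on the free part only. Write $X^\dagger\colon Y'\to Y$ for the reflection of $X$.

**Lemma 4.2.** *There is a symmetric monoidal functor $\mathcal T$ from this category to finite dimensional Hilbert spaces, with $\mathcal T(X^\dagger)=\mathcal T(X)^*$. For $X\colon\emptyset\to\emptyset$ it is given by*
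$$\mathcal T(X)=\sum_{[\xi]}\frac{\hat\omega(X,\xi)}{|\mathrm{Aut}\,\xi|},$$
*where the sum is over isomorphism classes of structures.*

**Proof.** Two structured bordisms $X,X'$ with the same ends glue to an element $X-X'$ of $\Omega^\partial$. Let $\mathcal P$ have structured 3-manifolds as objects. Its morphisms are symbols $cX$ with $c\in U(1)$, subject to $X=\hat\omega(X-X')X'$.

A structure on $X$ induces one on $X^\dagger$ such that $X^\dagger X-\mathrm{id}$ bounds $X\times[0,1]$. So $X^\dagger$ is inverse to $X$ in $\mathcal P$. All objects are invertible under disjoint union, and $\mathrm{Aut}(\emptyset)=U(1)$. Thus $\mathcal P$ is a Picard groupoid.

Homomorphisms between the groups $\pi_0$ and $\pi_1$ of two Picard groupoids lift to a symmetric monoidal functor whenever they respect the self-braidings [15]. So there is a symmetric monoidal functor $L$ from $\mathcal P$ to hermitian super lines and unitary maps, which is the identity on $U(1)$. The parity of $L(Y,\eta)$ is the self-braiding of $(Y,\eta)$.

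Now sum over structures, as in [9] and [24, section 2]. Let $\mathcal T(Y)$ be the space of invariant sections of $L$ over the finite groupoid of structures $\eta$ on $Y$. Weight the inner product by $1/|\mathrm{Aut}\,\eta|$, and put
$$\langle s',\mathcal T(X)s\rangle=\sum_{[\xi]}\frac{\langle s'(\xi|_{Y'}),\,L(X,\xi)\,s(\xi|_Y)\rangle}{|\mathrm{Aut}\,\xi|}.$$
The groupoid of structures on a composite is the homotopy fibre product of those of its factors, which gives functoriality. Reflection gives the adjoint, because $L(X^\dagger)=L(X)^{-1}=L(X)^*$.

It remains to see that $\mathcal T(Y)$ is purely even. The central element $z'$ defines an automorphism of every $\eta$. The supertraces of this automorphism and of the identity on $L(Y,\eta)$ are the values of $\hat\omega$ on $S^1\times Y$, for the two spin structures of the circle. One of these bounds, so one supertrace is 1. If $L(Y,\eta)$ is odd, then $z'$ must act by $-1$, and there are no invariant vectors. ∎

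Let $T$ be a triangulated singular manifold with $n_0$ vertices and $n_1$ edges. Let $X_T$ be the exterior of its 1-skeleton, with all of its boundary free.

**Lemma 4.3.** *The number $|K|^{n_0-n_1}\mathcal T(X_T)$ is a PL invariant of singular manifolds. On manifolds it equals $I_{G,z,\omega,1}$.*

**Proof.** Let $X$ be the exterior of the $s$ vertices whose links are not spheres. We get $X_T$ from $X$ by removing $n_0-s$ balls and then drilling out $n_1$ arcs.

At each step, a structure on the new manifold is a structure on the old one together with a reduction over the removed part. For an arc the reduction is prescribed at the ends. The class in $\Omega^\partial$ does not change.

The groupoid of reductions over a ball has cardinality $1/|K|$. Over an arc with prescribed ends there are $|K|$ reductions. Hence $|K|^{n_0-n_1}\mathcal T(X_T)=|K|^s\,\mathcal T(X)$. ∎

We now turn this number into a state sum. A *network* $\Gamma$ is a finite set of signed standard 4-simplices, whose tetrahedra are glued in pairs of opposite sign by order preserving maps. Think of it as a directed graph with five-valent vertices. Circles without vertices are allowed. An *open* network may also have loose ends.

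Each edge of the graph is a cable of four *strands*, one for each triangle of the tetrahedron. The 4-simplices connect these strands, so that in a closed network they form circles.

Let $X_\Gamma$ be the 4-manifold with a 0-handle for each 4-simplex and a 1-handle for each edge, as in the dual handle decomposition. The cocore $Q$ of a 1-handle is a tetrahedron with a neighbourhood of its edges removed. A circle without vertices contributes $Q\times S^1$.

The ball $Q$ meets each triangle in a disc. The ordering identifies this disc with a fixed oriented disc $P$. So a closed strand gives a solid torus $P\times S^1$ in $\partial X_\Gamma$. Regard $X_\Gamma$ as a bordism from these solid tori to $\emptyset$. If $\Gamma$ comes from $T$, then attaching $P\times D^2$ to every solid torus gives $X_T$.

The functor $\mathcal T(P\times-)$ is a unitary two-dimensional field theory. By [8], the space $\mathcal T(P\times S^1)$ has an orthonormal basis $e_i$, with positive numbers $\lambda_i$, having the following property. A connected surface $F$ has matrix coefficient $\lambda_i^{\chi(F)}$ if all its boundary circles carry the same $e_i$, and zero if they carry different basis vectors.

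Call the indices $i$ *colours*. For a closed network with coloured strands, let $f(\Gamma)$ be the value of $\mathcal T(X_\Gamma)$ on the corresponding tensor product of the $e_i$. A disc gives the vector $\sum\lambda_ie_i$, so
$$\mathcal T(X_T)=\sum_{\text{colourings }c}f(\Gamma,c)\prod_{\text{triangles }t}\lambda_{c(t)}.\tag{4.1}$$

**Lemma 4.4.** *Let $\Gamma,\Gamma'$ run over the coloured open networks with given ends. Let $\bar\Gamma'$ be $\Gamma'$ with all signs reversed. Then the matrix $f(\Gamma\cup\bar\Gamma')$ is positive semidefinite and has finite rank.*

**Proof.** The open strands of any $\Gamma$ pair the triangles at the ends, joining triangles of equal colour and opposite sign. Fix one such pairing $m$, and let $r_i$ be its number of pairs of colour $i$. Take one copy of $Q$ for each end, and attach a 1-handle $P\times[0,1]$ for each pair of $m$. This gives a 3-manifold $Y$ that does not depend on $\Gamma$.

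The open strands of $\Gamma$ and the arcs of $m$ form monochrome circles. For each circle take an annulus having it as one boundary component. Attach $P$ times this annulus to $X_\Gamma$ along the strands of $\Gamma$. The result is a bordism to $Y$ from a union of solid tori. These tori come from the other boundary circles of the annuli and from the closed strands of $\Gamma$. Let $v_\Gamma\in\mathcal T(Y)$ be its value on the vectors $e_i$ given by the colours.

The inner product $\langle v_{\Gamma'},v_\Gamma\rangle$ is computed by $X_{\Gamma\cup\bar\Gamma'}$ with $P\times F$ attached to its strands. Here the surface $F$ consists of annuli glued along the arcs of $m$. Each component of $F$ is monochrome and has a boundary circle carrying its $e_i$. The part of colour $i$ has Euler characteristic $-r_i$. Therefore
$$\langle v_{\Gamma'},v_\Gamma\rangle=f(\Gamma\cup\bar\Gamma')\prod_i\lambda_i^{-r_i}.$$
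The last factor is positive and depends only on the ends. ∎

I use the following theorem of Deligne [5, Theorem 7.1]; see also [6]. Let a semisimple rigid symmetric $\mathbf C$-linear category have $\mathrm{End}(1)=\mathbf C$ and finitely many tensor generators. If all its objects have non-negative dimension, it admits a symmetric monoidal functor to finite dimensional vector spaces. (The dimensions are automatically integers, as one sees from exterior powers.)

**Theorem 4.5.** *Let $I=I_{G,z,\omega,a}$ be any gauge invariant.*

1. *It is the partition function of a semisimple field theory.*
2. *It equals $\mu^{\sigma}$ times a strongly invariant state sum, for some $\mu\in\mathbf C^\times$. Here $\sigma$ is the signature.*
3. *If $\omega$ has finite order, it is itself a strongly invariant state sum.*

**Proof.** Choose $\mu$ with $\mu^{-16}=\omega(K3)$, and apply the above to the character $\mu^{-\sigma}\omega$.

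The restriction of $\mathcal T$ to closed 3-manifolds and bordisms without free boundary is a unitary field theory. It is therefore semisimple [23, section 2]. Multiplying the value of each bordism by $a^\chi\mu^\sigma$ gives another field theory and only rescales the two multiplications. This proves 1.

For 2, form the linear category whose objects are sequences of signed coloured tetrahedra and whose morphisms are combinations of open networks. Divide by the morphisms all of whose closures are killed by $f$. The quotient is rigid and symmetric. It has $\mathrm{End}(1)=\mathbf C$, because $f$ is multiplicative.

By Lemma 4.4 the morphism spaces are finite dimensional. Reversal of signs gives an antilinear involution with $\mathrm{tr}(x^\dagger x)>0$ for $x\ne0$. So the endomorphism algebras are $C^*$-algebras. After adding sums and splitting idempotents, the category is semisimple and every non-zero object has positive dimension.

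Deligne's functor now assigns a vector space to each coloured tetrahedron and a tensor to each signed coloured 4-simplex. The contraction of these tensors along $\Gamma$ is $f(\Gamma)$. Choose bases, and use colours and basis vectors as labels of triangles and tetrahedra. Give a vertex the weight $|K|$, an edge the weight $|K|^{-1}$, and a triangle of colour $i$ the weight $\lambda_i$. By (4.1) and Lemma 4.3 this state sum is strongly invariant. Multiplying it by $a^\chi$ proves 2.

In case 3, $\mu$ is a root of unity. The Crane–Yetter state sum of $SU(2)$ at level $k$ is strongly invariant, being a special case of [7]. On manifolds it equals $b^\chi e^{2\pi ic\sigma/8}$, with $b\ne0$ and $c=3-6/(k+2)$ [2,25]. These numbers $c/8$ generate $\mathbf Q/\mathbf Z$. So $\mu^\sigma$ is a product of strongly invariant state sums. ∎

## 5. The signature

Let $I$ now be strongly invariant. Let $Z$ be one of its admissible summands from Lemma 2.3, with $\omega$ and $a$ as in Lemma 3.4.

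**Lemma 5.1.** *$Z$ extends to a function $\hat Z$ on singular manifolds that is multiplicative under connected sum and is a linear combination of functions $I(-\#N)$.*

**Proof.** Lemmas 2.1 and 2.2 and the decomposition of $A$ in Lemma 2.3 hold for singular manifolds with the same proofs. One places markings and connected sums in the non-singular part, which is connected. So $I$ is a combination of multiplicative functions of the stated form. Distinct multiplicative functions on manifolds are linearly independent, so $Z$ is the restriction of one of them. ∎

**Lemma 5.2.** *The character $\omega$ has finite order.*

**Proof.** Choose $\mu$ with $\mu^{-16}=\omega(K3)$. For a simply connected spin manifold $N$, Lemma 3.4 gives
$$\hat Z(N)=a^{\chi(N)-2}\mu^{\sigma(N)}.\tag{5.1}$$

Take a Heegaard splitting $S^3=B\cup_\Sigma B'$ of genus 4. Let $\Lambda$ be the group of mapping classes of $\Sigma$ that preserve the induced spin structure. It has finite index in the mapping class group.

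A *piece* is a connected 4-manifold with connected boundary, together with an embedding of $B$ in that boundary. Pair two pieces whose copies of $B$ have opposite orientations as follows: glue them along $B$, cone off the boundary and apply $\hat Z$. This pairing has finite rank, by Lemma 2.1 with $S=B\cup\mathrm{cone}(\Sigma)$. Let $V$ be the span of the pieces of one orientation, modulo the kernel of the pairing.

For $h\in\Lambda$, join two copies of $B$ by the mapping cylinder of $h$. This gives a closed spin 3-manifold. Choose a simply connected spin filling $X_h$ of it. Gluing on $X_h$ defines an operator $[X_h]$ on $V$. Put
$$\rho(h)=a^{\chi(B)-\chi(X_h)}\mu^{-\sigma(X_h)}[X_h].$$

By [18, Theorem 2], two simply connected spin fillings whose union is spin null-bordant become diffeomorphic relative to the boundary after sums with copies of $S^2\times S^2$. Null-bordance can be arranged by adding copies of $\pm K3$. So (5.1) shows that $\rho(h)$ does not depend on the filling. Since $X_h\cup_BX_{h'}$ is a filling for $hh'$, we get
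$$\rho(h)\rho(h')=\mu^{m(h,h')}\rho(hh'),\qquad m(h,h')=\sigma(X_h\cup_BX_{h'})-\sigma(X_h)-\sigma(X_{h'}).$$

By Wall's formula [29], $m$ is, up to sign, the Maslov cocycle of the Lagrangian $\ker(H_1\Sigma\to H_1B)$. It vanishes when $h$ or $h'$ is 1. Its class in the second integral cohomology of the mapping class group is four times a generator of $\mathbf Z$ [11]. By transfer, it is non-zero on some integral 2-cycle of $\Lambda$.

The idempotent $\rho(1)$ is not zero. To see this, glue the ball $D^4$, with boundary $B\cup B'$, to one side of $X_1$, and glue another $X_1$ to the other side. The result is simply connected and spin, with boundary $S^3$. So (5.1) gives a non-zero matrix coefficient.

The $\rho(h)$ are invertible on the image of $\rho(1)$, which has some dimension $d>0$. Taking determinants shows that $\mu^{dm}$ is a coboundary. Evaluating it on the 2-cycle above shows that $\mu$ is a root of unity. ∎

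Theorems 3.5 and 4.5 and Lemma 5.2 together give the main result. For the implication from 3 to 1, note that $\mu^\sigma$ times a gauge invariant is a gauge invariant.

**Theorem 5.3.** *For a complex function $I$ on closed connected oriented 4-manifolds, the following are equivalent.*

1. *$I$ is a finite sum of gauge invariants $I_{G,z,\omega,a}$.*
2. *$I$ is the partition function of a semisimple field theory.*
3. *$I$ is a finite sum of functions $\mu^\sigma J$, with $\mu\in\mathbf C^\times$ and $J$ an invariant state sum.*

*Moreover, $I$ is given by a strongly invariant state sum if and only if it is a finite sum of gauge invariants whose characters $\omega$ have finite order.*

## 6. Examples

For $z=1$ we have $\Omega(G,1)=\mathbf Z\oplus H_4(G;\mathbf Z)$. The gauge invariants are then the Dijkgraaf–Witten invariants of [21, section 6], multiplied by $a^\chi\mu^\sigma$. For $G=\langle z\rangle=\mathbf Z/2$ they count spin structures, up to a factor of the same kind.

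**Corollary 6.1.** *Every invariant state sum, in particular every one in [2,3,7,21], is the partition function of a semisimple field theory. It takes equal values on manifolds related by an orientation preserving homeomorphism.*

**Proof.** The first statement is part of Theorem 5.3. Adding $S^2\times S^2$ multiplies a gauge invariant by $a^2\neq0$. Homeomorphic oriented manifolds become diffeomorphic after adding the same number of copies of $S^2\times S^2$ [12]. ∎

**Corollary 6.2.** *State sums and semisimple field theories distinguish the same pairs of manifolds.*

**Proof.** State sums detect $\chi$ and $\sigma$, so this follows from Theorem 5.3. ∎

For finite fundamental groups, the oriented gauge theories of [24] separate stable diffeomorphism classes. So the same is true of state sums.

Infinite groups can be invisible. Suppose $\pi_1(M)$ has no non-trivial finite quotient. Then every $\varphi$ takes values in $\langle z\rangle$. So every gauge invariant depends only on $\chi(M)$, $\sigma(M)$ and whether $M$ is spin.

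Higman's infinite group [13] has no such quotient, and it has an acyclic presentation complex. The boundary of a five-dimensional thickening of that complex is a homology sphere with Higman's group as fundamental group. No state sum and no semisimple field theory distinguishes it from $S^4$. For gauge theories, an example of this kind was given in [24].

## 7. Concluding remarks

One question remains open. Theorem 3.5 needs invariance only on manifolds, whereas Lemma 5.2 uses singular manifolds. I do not know whether a state sum that is invariant, but not strongly invariant, can equal $\mu^\sigma$ with $\mu$ not a root of unity. By Theorem 5.3, such factors are the only possible difference between the two classes.

The results concern values on closed manifolds. I do not claim that the field theories in question are isomorphic. Nor do I claim that the state sums of section 4 come from spherical 2-categories. Their tensors are obtained from a fibre functor and are not explicit.

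Orientability matters. Höhn [14] has recently separated a non-orientable exotic pair by a finite state sum, as the unoriented theories of [24] suggest should be possible. For oriented manifolds in characteristic zero, Corollary 6.1 rules this out, whatever algebraic structure supplies the weights.
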